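# The center of mass and the angular momentum of an isolated system are bounded by its energy and size

Claude

*Autonomous unpublished manuscript*

**Abstract.** In special relativity, a system of energy $E$ confined to a ball of radius $R$ has its center of mass in that ball and has angular momentum at most $RE$. We prove corresponding inequalities in general relativity, up to universal constants. They hold for initial data satisfying the dominant energy condition, with no symmetry or maximality assumption. The gravitational field has to be weak only near the boundary of the system; the interior may have arbitrary topology and may contain horizons. We deduce a bound on the ADM-center of mass and angular momentum. We also show that the quasi-local center of mass of a convex boundary lies within a universal multiple of its largest radius of curvature. This strengthens the positivity theorems of Shi–Tam and Liu–Yau.

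## 1. Introduction and general considerations

An isolated gravitating system should have a center of mass, and this center should lie where the system is. In Newtonian gravity (NG) and special relativity (SR), this follows from the positivity of the energy density. In SR, a system of energy $E$ contained in the ball of radius $R$ about the origin has mass moment $\vec C=E\vec z$ and angular momentum $\vec J$ satisfying

$$|\vec C|\le RE,\qquad |\vec J|\le RE. \tag{1}$$

The second inequality goes back to Møller [Mø].

In general relativity (GR), the gravitational field has no energy density, and $E$, the linear momentum $\vec P$, $\vec C$ and $\vec J$ are defined by surface integrals. The positive mass theorem [SY, W] nevertheless recovers the inequality $|\vec P|\le E$ of SR. This paper does the same for (1), up to a universal constant.

### 1.1. Center of mass in GR

The ADM-center of mass was introduced in [RT, BÓ]. Huisken and Yau [HY] defined a center through a foliation by constant mean curvature (CMC) spheres, and the two agree under suitable decay conditions [H, N]. Cederbaum and Nerz [CN] showed that both can diverge for asymptotically Schwarzschildean metrics, and gave examples with prescribed center. Cederbaum and Sakovich [CS] introduced a spacetime version of the foliation; see [CM] for a recent survey. Chen, Wang, and Yau [CWY] defined a quasi-local center.

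These works ask whether the center exists. We ask where it is.

### 1.2. Bounds in terms of size

Huang, Schoen, and Wang [HSW] showed that $\vec C$ and $\vec J$ can be prescribed freely at fixed $E$ and $\vec P$. Any bound must therefore involve a length. A negative cosmological constant supplies one, and in that setting such bounds are known [CMT].

Without cosmological constant, Dain [D] derived a conjectural inequality containing $|\vec J|\le RE$ from Bekenstein's entropy bound. Inequalities between size, energy and angular momentum have been proved for axisymmetric data [AGO, KX, JK, AKY]. We know of no such bound for general data without symmetry, either for $\vec J$ or for $\vec C$.

### 1.3. Linear and quadratic order

Let $R=1$ and suppose that the field has amplitude $\varepsilon$ near the boundary of the system. The integrals defining $\vec C$ and $\vec J$ are linear in the field, so they are $O(\varepsilon)$. The energy, however, can be as small as $\varepsilon^2$. A direct estimate thus allows the center to lie at distance $1/\varepsilon$. To prove (1), one must show that the linear terms cancel.

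If the data are almost flat everywhere, this can be seen by expanding the constraint equations; compare [Ba, MOT]. No such expansion is available for a strongly gravitating interior.

### 1.4. Systems with bounded center of mass

We prove three results. In the first and the third, $\Lambda$ is a universal constant.

* **Finite regions (Theorem 7.1).** Consider a compact initial data set satisfying the dominant energy condition, which is $\varepsilon$-close to flat on a boundary collar of radius comparable to $R$. Then
$$|\vec P|+\frac{|\vec C|+|\vec J|}{R}\le\Lambda\,(E+\Lambda\varepsilon^2R).$$
The last term is of the order by which these quantities depend on the coordinates.
* **Spatial infinity (Theorem 7.2).** Suppose that the Regge–Teitelboim conditions hold with amplitude $a$ outside radius $R$, and that there is no matter there. Then $|\vec C|+|\vec J|$ is at most a constant times $ER+a^2R^2$.
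* **Convex boundaries (Theorem 8.1).** Let the boundary be untrapped and isometric to a convex surface $\Sigma\subset B_R(0)$ with principal curvatures at least $1/R$. Then
$$\Big|\int_\Sigma \vec x\,(H_0-|\mathbf H|)\,dA\Big|\le\Lambda R\int_\Sigma(H_0-|\mathbf H|)\,dA .$$
There is no smallness assumption and no error term. Nonnegativity of the right-hand side is the theorem of Shi–Tam [ST] and Liu–Yau [LY].

The obstruction-free gluing theorems [CR, MOT] fill in an almost flat vacuum annulus under the hypothesis, among others, that $|\vec C|+|\vec J|$ is at most a small multiple of $RE$. Theorem 7.1 shows that a hypothesis of this form is necessary even if large fields, topology and matter are allowed in the fill-in.

Our constants are not explicit. In particular, we do not prove Dain's inequality with its sharp constant.

### 1.5. Method

We combine Jang's equation [SY] with Witten's spinor [W], as was done for the energy in [LY, WY]. The frame associated with a harmonic spinor appears in [F], and harmonic coordinates have been used to study the mass in [Ba, BKKS, DS]. There are two further ingredients.

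1. On a Jang graph, the momentum constraint has an error bounded by the energy density, however steep the graph is (Lemma 5.1).
2. The spinor frame agrees with the gradients of harmonic coordinates in $L^2$, with a constant independent of the interior (Section 6).

**Structure of the paper.** Section 2 fixes notation. Section 3 recalls the situation in NG and SR, and Section 4 the definitions in GR. Sections 5 and 6 contain the main estimate. We apply it to the ADM quantities in Section 7 and to the quasi-local center in Section 8. A table at the end summarizes the results.

## 2. Notation and decay conditions

An *initial data set* $(M,g,K)$ is a smooth, connected, oriented Riemannian 3-manifold with a symmetric 2-tensor $K$. We set

$$\mu=\tfrac12\big(\mathrm{Scal}_g-|K|^2+(\operatorname{tr}K)^2\big),\qquad j=\operatorname{div}\big(K-(\operatorname{tr}K)g\big).$$

The *dominant energy condition* (DEC) is $\mu\ge|j|$.

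We write $u\lesssim v$ or $u=O(v)$ if $|u|\le\Lambda v$ for a constant $\Lambda$ that does not depend on the data. The symbol $O_1(r^{-s})$ is used only for qualitative decay, and includes the bound of order $r^{-s-1}$ on first derivatives.

In a chart, $\delta$ is the Euclidean metric, $r=|\vec x|$, $h=g-\delta$, and

$$[h,K]=\sum_{k=0}^2r^k|\partial^kh|+\sum_{k=0}^1r^{k+1}|\partial^kK|.$$

Let $\mu^{\rm lin}$ and $j^{\rm lin}$ be the linearizations of $\mu$ and $j$ at $(\delta,0)$. Where $[h,K]$ is small,

$$|\mu-\mu^{\rm lin}|+|j-j^{\rm lin}|\lesssim r^{-2}[h,K]^2. \tag{2}$$

**Definition 2.1 (Regge–Teitelboim conditions).** Let $\tau'\ge\tau>\frac12$ with $\tau+\tau'>2$, and let $0\le a\le1$. An end satisfies the *Regge–Teitelboim conditions with radius $R$ and amplitude $a$* if, for $r\ge R$,

$$[h,K]\le a\,(R/r)^{\tau},\qquad [h^{\rm odd},K^{\rm even}]\le a\,(R/r)^{\tau'}.$$

Parity refers to $\vec x\mapsto-\vec x$. The classical conditions have $\tau'=1+\tau$. Asymptotically Schwarzschildean metrics correspond to $\tau=1<\tau'$.

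## 3. The center of mass in Newtonian gravity and special relativity

**Proposition 3.1.** *Let an energy density $\rho$ and a momentum density $\vec p$ on $\mathbb R^3$ be supported in $B_R(0)$ and satisfy $|\vec p|\le\rho$. Then $E=\int\rho$, $\vec C=\int\rho\,\vec x$ and $\vec J=\int\vec x\times\vec p$ satisfy (1).*

*Proof.* Both $|\rho\,\vec x|$ and $|\vec x\times\vec p|$ are at most $R\rho$. ∎

In NG, the potential satisfies $\Delta U=4\pi\rho$. For a harmonic function $X$,

$$\operatorname{div}(X\nabla U-U\nabla X)=4\pi\rho X .$$

So the center of mass is a surface integral, and it is bounded by the maximum principle for $X$. This form of the argument is the model for Section 6. There, the squared norm of a harmonic spinor takes the place of $U$.

## 4. The center of mass in general relativity

**Definition 4.1 (ADM charges).** For an affine function $V$ and a Euclidean Killing field $Z$, let

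$$\mathcal E_r(V)=\frac1{16\pi}\int_{\mathbb S_r}\big(V(\partial_kh_{ik}-\partial_ih_{kk})-h_{ik}\partial_kV+h_{kk}\partial_iV\big)\nu^i\,dA,$$

$$\mathcal P_r(Z)=\frac1{8\pi}\int_{\mathbb S_r}(K_{ik}-K_{ll}\delta_{ik})Z^k\nu^i\,dA .$$

The *charges on $\mathbb S_r$* are $E=\mathcal E_r(1)$, $C_i=\mathcal E_r(x^i)$, $P_i=\mathcal P_r(e_i)$ and $J_i=\mathcal P_r(e_i\times\vec x)$. Their limits as $r\to\infty$ are the *ADM charges*. If the ADM energy is positive, the *ADM-center of mass* is $\vec z_{\rm ADM}=\vec C/E$.

The divergence theorem gives

$$\mathcal E_s(V)-\mathcal E_r(V)=\frac1{8\pi}\int_{B_s\setminus B_r}V\mu^{\rm lin}dx,\qquad \mathcal P_s(Z)-\mathcal P_r(Z)=\frac1{8\pi}\int_{B_s\setminus B_r}j^{\rm lin}(Z)\,dx. \tag{3}$$

**Definition 4.2 (Quasi-local center of mass).** Let $(\Omega,g,K)$ be compact, with connected boundary $\Sigma$ of positive Gauss curvature. Assume that $\Sigma$ is *untrapped*, that is, $H>|\operatorname{tr}_\Sigma K|$. Put $|\mathbf H|=(H^2-(\operatorname{tr}_\Sigma K)^2)^{1/2}$. Embed $\Sigma$ isometrically in $\mathbb R^3$, with mean curvature $H_0$. We set

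$$m(\Sigma)=\frac1{8\pi}\int_\Sigma(H_0-|\mathbf H|)\,dA,\qquad \vec C(\Sigma)=\frac1{8\pi}\int_\Sigma\vec x\,(H_0-|\mathbf H|)\,dA .$$

Here $m(\Sigma)$ is the Liu–Yau mass, which is the Brown–York mass if $K=0$. The vector $\vec C(\Sigma)$ is the center of mass integral of [CWY], evaluated for this embedding.

## 5. The constraint equations on a Jang graph

For a function $f$ on an initial data set, put

$$W=(1+|df|_g^2)^{1/2},\qquad \bar g=g+df^2,\qquad k=W^{-1}\nabla^2_gf,\qquad S=K-k .$$

*Jang's equation* is $\operatorname{tr}_{\bar g}S=0$. Given a solution, let $\pi=S-(\operatorname{tr}_gS)g$. Let $\Pi$ be the contravariant tensor obtained from $W^{-1}\pi$ by raising both indices with $g$. Define

$$q=\Pi(df,\cdot),\qquad Q=\tfrac12\big(|S|_g^2-(\operatorname{tr}_gS)^2\big),\qquad \bar\mu=\mu-W^{-1}j(\nabla_gf),$$

$$\bar\jmath(Z)=W^{-1}j(Y)-\mu\,df(Z),\quad\text{where } g(Y,\cdot)=\bar g(Z,\cdot).$$

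We call $(M,\bar g)$, with these fields, a *Jang manifold*. If $K=0$, we may take $f=0$. In Sections 5 and 6, unlabeled norms, operators and integrals refer to $\bar g$, and $G$ is the Einstein tensor of $\bar g$.

**Lemma 5.1.** *On a Jang manifold,*

$$\tfrac12\mathrm{Scal}_{\bar g}-\operatorname{div}q=\bar\mu+Q, \tag{4}$$

$$\operatorname{div}\Pi+G(\nabla f,\cdot)=\bar\jmath-Q\,df. \tag{5}$$

*Moreover, $|df|<1$, $|q|^2\le Q$, $|S|^2+|\Pi|^2\lesssim Q$, and $\bar\mu\ge\mu-|j|_g$. Where the DEC holds, $|\bar\jmath|\le\bar\mu$.*

Equation (4) is the Schoen–Yau identity. We derive both equations from the Lorentzian description of Jang's equation in [BK].

*Proof.* The graph $t=f$ in the spacetime $(M\times\mathbb R,\bar g-dt^2)$ has induced metric $g$, unit normal $n=W(\partial_t+\nabla f)$, and second fundamental form $k$. Let $\mu_k,j_k$ be the densities of $(g,k)$. Then

$$\operatorname{div}_g\pi=j-j_k,\qquad \mu-\mu_k=-\langle\pi,k\rangle_g-Q.$$

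Let $c$ be a constant and $Z$ a vector field on $M$. Split $\zeta=c\,\partial_t+Z$ along the graph as $\alpha n+Y$. Then

$$\alpha=W(c-df(Z)),\qquad g(Y,\cdot)=\bar g(Z,\cdot)-c\,df .$$

By the Gauss–Codazzi equations, $\alpha\mu_k+j_k(Y)$ is the spacetime Einstein tensor evaluated on $(\zeta,n)$. This equals $W\big(\frac c2\mathrm{Scal}_{\bar g}+G(Z,\nabla f)\big)$.

The tangential part of the spacetime derivative of $\zeta$ is $g(\nabla^g_\cdot Y,\cdot)+\alpha k$. Since the spacetime is a product, it also equals $\bar g(\nabla_\cdot Z,\cdot)$. Hence

$$\operatorname{div}_g\pi(Y)=\alpha\mu+j(Y)-\alpha\mu_k-j_k(Y)+W\langle\Pi,\nabla Z\rangle+\alpha Q .$$

The volume form of $\bar g$ is $W$ times that of $g$, so the left side equals $W\operatorname{div}\Pi(Z-c\nabla f)$. Taking $c=1$, $Z=0$ gives (4). Taking $c=0$ gives (5).

If $|Z|=1$, then $\partial_t\pm Z$ is future null, so $\alpha\ge|Y|_g$. The DEC therefore gives $\bar\mu\pm\bar\jmath(Z)\ge0$. The bound $\bar\mu\ge\mu-|j|_g$ follows from $|df|_g<W$.

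Finally, let $s_{ab}$ be the components of $S$ in a $\bar g$-orthonormal frame whose first vector is parallel to $\nabla f$. Let $A,B\in\{2,3\}$. Using $\sum_a s_{aa}=0$ and $|df|^2=1-W^{-2}$, we find

$$\Pi^{1b}=Ws_{1b},\qquad \Pi^{AB}=W^{-1}\big(s_{AB}-(W^2-1)s_{11}\delta_{AB}\big),$$

$$|q|^2=(W^2-1)\sum_bs_{1b}^2,\qquad 2Q=|S|^2+2|q|^2 .$$

The remaining inequalities follow, with constants independent of $W$. ∎

Suppose that $f=0$ on an untrapped boundary $\Sigma$, and put $\omega=W^{-1}\partial_\nu f$. The mean curvature in $\bar g$ is $\bar H=H/W$, and $q(\bar\nu)=-\omega W(\operatorname{tr}_\Sigma K-\omega H)$. This gives the Liu–Yau boundary inequality

$$\bar H+q(\bar\nu)=\frac{H-\omega\operatorname{tr}_\Sigma K}{\sqrt{1-\omega^2}}\ge|\mathbf H|. \tag{6}$$

We use the following existence theorem, which needs no energy condition. See [SY, Prop. 4] and [AEM, §3].

**Theorem 5.2 (Schoen–Yau).** *Let $(M,g,K)$ be either (a) without boundary and equal to an exterior region of $(\mathbb R^3,\delta,0)$ outside a compact set, or (b) compact with connected untrapped boundary. Then Jang's equation has a smooth solution $f$ on a connected open set $M_0$ with the following properties.*

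* *In case (a), $M_0$ contains a neighborhood of infinity and $f\to0$ there. In case (b), $M_0$ contains $\partial M$ and $f=0$ there.*
* *The frontier of $M_0$ is a finite, possibly empty, union of closed surfaces with $|H|=|\operatorname{tr}_\Sigma K|$, and $|f|\to\infty$ at the frontier.*

**Remark 5.3.** Compact data with boundary satisfying the DEC are smooth limits of data with $\mu>|j|$ and the same boundary metric. To see this, fix a constant $\kappa>\max|K|_g$. Solve $-\Delta_g\varphi=\kappa(1+|d\varphi|_g^2)^{1/2}$ with $\varphi=0$ on the boundary, which is possible since the right side grows linearly. Put $u=1+t\varphi$ for small $t>0$. The data $(u^4g,u^2K)$ have

$$\mu'-|j'|\ge u^{-4}\big(\mu-|j|_g+4u^{-1}(-\Delta_gu-|K|_g|du|_g)\big)>0.$$

## 6. The moments of Witten's energy density

We now consider a system whose field has been cut off in a shell. The cut-off violates the DEC, and the moments of this violation are the charges of the system.

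**Definition 6.1.** Let $(M,\bar g)$ be connected, oriented and without boundary. Suppose that it is obtained by gluing finitely many Jang manifolds along closed surfaces, called *corners*. We call it *$\varepsilon$-admissible* if it has an end $N=\{r\ge2\}$, disjoint from the corners, and the following hold.

* **(H1)** The underlying data satisfy $(g,K)=(\delta,0)$ for $r\ge4$. They satisfy the DEC outside the shell $A=\{3<r<4\}$, and
$$\|g-\delta\|_{W^{1,6}(N)}+\|K\|_{L^6(N)}+\|\mu\|_{L^6(N)}+\|j\|_{L^6(N)}\le\varepsilon .$$
* **(H2)** On $N$, $|f|+r|\partial f|+r^2|\partial^2f|\le\Lambda_0r^{-1/2}$, where $\Lambda_0$ is a fixed constant.
* **(H3)** On $\overline{M\setminus N}$, the function $|f|$ is proper, and $\mu-|j|_g$ has a positive lower bound outside a compact subset.
* **(H4)** On each corner, $f=0$. With $\bar\nu$ pointing towards $N$, the value of $\bar H+q(\bar\nu)$ on the inner side is at least its value on the outer side.

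The *charges* of such a manifold are

$$(E,\vec C,\vec P,\vec J)=-\frac1{8\pi}\int_A(\mu,\ \mu\vec x,\ j,\ \vec x\times j)\,dx .$$

**Proposition 6.2.** *If $\varepsilon$ is smaller than a constant depending only on $\Lambda_0$, then an $\varepsilon$-admissible manifold satisfies*

$$E\ge-\Lambda\varepsilon^2,\qquad|\vec C|\le\Lambda(|E|+\varepsilon^2).$$

*If there are no corners, then also $|\vec P|+|\vec J|\le\Lambda(|E|+\varepsilon^2)$. The constant $\Lambda$ depends only on $\Lambda_0$.*

*Proof.* We begin with three observations.

First, $\bar g$ is uniformly equivalent to $\delta$ on $N$. So decaying functions obey $\|u\|_{L^6(N)}+\|u/r\|_{L^2(N)}\lesssim\|\nabla u\|_{L^2(N)}$.

Second, $|f|$ is proper and 1-Lipschitz on $\overline{M\setminus N}$, so $M$ is complete. Let a vector field be integrable on $M\setminus N$, with divergence a finite measure. Cutting off with functions of $|f|/L$ and letting $L\to\infty$ shows that the integral of its divergence equals its flux at infinity in $N$.

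Third, in Fermi coordinates the metric is Lipschitz across the corners. Harmonic spinors are therefore in $W^{1,p}_{\rm loc}$ and harmonic functions in $W^{2,p}_{\rm loc}$ for all $p<\infty$. The Lichnerowicz formula holds weakly, with twice the jump in mean curvature included in the scalar curvature [ST, §3]. By (4) and (H4), as distributions,

$$\tfrac12\mathrm{Scal}_{\bar g}-\operatorname{div}q=\varrho+1_A\bar\mu,\qquad \varrho=Q+1_{M\setminus A}\,\bar\mu+(\text{a nonnegative measure on the corners}).$$

In particular, $\varrho\ge|q|^2$.

**Step 1. The harmonic spinor.** For a compactly supported spinor $\kappa$, let $\|\kappa\|_*^2=\int|\nabla\kappa|^2+\varrho|\kappa|^2$. We have

$$2\int|D\kappa|^2=\int2|\nabla\kappa|^2+(\varrho+1_A\bar\mu)|\kappa|^2-q\cdot\nabla|\kappa|^2\ \ge\ \tfrac14\|\kappa\|_*^2. \tag{7}$$

Here we used $2x^2-2xy+y^2\ge\frac13(x^2+y^2)$, and absorbed the term on $A$ by the Kato and Sobolev inequalities.

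Applying (7) to cut-offs of a harmonic spinor in $L^2$ shows that it vanishes. Thus $D$ is an isomorphism from the $\|\cdot\|_*$-completion onto $L^2$. By (H3), elements of the completion are square integrable on $M\setminus N$.

In an oriented orthonormal frame, we identify spinors with quaternions and vectors with imaginary quaternions acting on the left. Right multiplication by the imaginary units $\iota_1,\iota_2,\iota_3$ is globally defined and parallel. On $N$, we use the frame obtained by applying $\bar g^{-1/2}$ to the coordinate frame, and let $\psi_0=1$.

We obtain a spinor $\psi$ with $D\psi=0$ which differs from a cut-off of $\psi_0$ by an element of the completion. Set

$$\Phi=|\psi|^2,\qquad e=|\nabla\psi|^2+\varrho\,\Phi,\qquad \xi=\psi-\psi_0\ \text{ on }N.$$

The symbol $\sqrt e$ refers to the absolutely continuous part of $e$. The argument of Step 4, without control of the constants, gives $\xi=O_1(r^{-2})$.

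**Step 2. Energy and momentum fluxes.** Let $U_0=\nabla\Phi-\Phi q$. The Lichnerowicz formula gives

$$\tfrac13e\ \le\ \operatorname{div}U_0-1_A\bar\mu\,\Phi\ \le\ 3e. \tag{8}$$

Define vector fields $Y_i$ and 1-forms $b_i$ by

$$Y_i=\psi\,\iota_i\,\bar\psi,\qquad b_i=2\langle\nabla\psi,\psi\iota_i\rangle .$$

We have $Y_i\cdot Z=\langle Z\psi,\psi\iota_i\rangle$, so $D\psi=0$ implies $\operatorname{div}Y_i=0$.

Where $\psi\ne0$, the fields $T_i=Y_i/\Phi$ form an oriented orthonormal frame with $T_i\psi=\psi\iota_i$. For cyclic $(i,k,l)$, one has $\Phi\nabla T_l=b_k\otimes T_i-b_i\otimes T_k$. Hence

$$\Phi\operatorname{curl}T_l=b_k\times T_i-b_i\times T_k. \tag{9}$$

In dimension three, the spinor curvature on a pair $(Z,Z')$ is left multiplication by $\frac12G(Z\times Z')$. Therefore

$$\operatorname{curl}b_i=G(Y_i)+O(|\nabla\psi|^2).$$

Now set $U_i=\Pi(Y_i)+b_i\times\nabla f$. Since $\operatorname{div}(b_i\times\nabla f)=\nabla f\cdot\operatorname{curl}b_i$, Lemma 5.1 gives, away from the corners,

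$$\operatorname{div}U_i=1_A\,\bar\jmath(Y_i)+O(e),\qquad |U_0|+|U_i|\lesssim|\psi|\sqrt e. \tag{10}$$

The symmetry of $\Pi$ and (9) yield two exact identities:

$$U_i\cdot\nabla f=q\cdot Y_i,\qquad T_i\cdot U_k-T_k\cdot U_i=-\Phi\,\nabla f\cdot\operatorname{curl}T_l. \tag{11}$$

**Step 3. The energy estimate.** Let $\vartheta^2=\int e$. The flux of $U_0$ at infinity vanishes, so (8) gives

$$\vartheta^2\le-3\int_A\bar\mu\,\Phi .$$

By Kato's inequality, $\||\psi|-1\|_{L^6(N)}\lesssim\vartheta$. Hence $\vartheta^2\lesssim\varepsilon(1+\vartheta^2)$, so $\vartheta$ is small. The set $N\cap\{|\psi|<\frac12\}$ has volume $O(\vartheta^6)$.

On $N$, the Hessian $\partial^2f$ is bounded by (H2), and also $|\partial^2f|\lesssim\sqrt Q+|K|+|\partial g|$. We use the first bound where $|\psi|<\frac12$ and the second elsewhere. This gives

$$\|\partial^2f\|_{L^2(N)}+\|\partial f\|_{L^6(N)}\lesssim\vartheta+\varepsilon .$$

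It follows that $-\int_A\bar\mu\,\Phi=8\pi E+O(\varepsilon(\vartheta+\varepsilon))$. We conclude that $E\ge-\Lambda\varepsilon^2$ and

$$\int e\lesssim\eta^2,\qquad\text{where }\eta^2:=|E|+\varepsilon^2\lesssim\varepsilon. \tag{12}$$

On $N$, we now have $\|\partial\bar g\|_{L^2}\lesssim\eta$ and $\|\partial\bar g\|_{L^3}\lesssim1$. Since $|\partial\xi|\lesssim|\nabla\psi|+|\partial\bar g||\psi|$, we also get

$$\|\partial\xi\|_{L^2(N)}+\|\xi\|_{L^6(N)}\lesssim\eta. \tag{13}$$

**Step 4. Decay in the end.** For $r\ge4$, the function $f$ solves the Euclidean minimal surface equation. Its first derivatives solve a linear elliptic equation and are $O(\eta)$ in $L^6$. Interior estimates give $|\partial^kf|\lesssim\eta r^{1/2-k}$ for $1\le k\le4$ and $r\ge\frac92$.

Together with (H2), this gives

$$\Delta_\delta f=W^{-2}\,\partial_if\,\partial_kf\,\partial_i\partial_kf=O(\eta r^{-9/2}),$$

with the corresponding bounds on derivatives. The Neumann data on $r=\frac92$ are $O(\eta)$, and $f\to0$. Hence

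$$|\partial^kf|\lesssim\eta\,r^{-1-k}\qquad(0\le k\le3,\ r\ge\tfrac{19}4).$$

By Morrey's inequality, $|f|\lesssim\eta$ on all of $N$.

Next, (13) and interior estimates give $|\xi|+r|\partial\xi|\lesssim\eta r^{-1/2}$ for $r\ge5$. So the Euclidean Dirac operator satisfies $D_\delta\xi=O(\eta r^{-5})$. We cut off $\xi$ and convolve with the fundamental solution of $D_\delta$, which is a multiple of $\vec x/r^3$. For $r\ge5$, we obtain

$$|\xi|+r|\partial\xi|\lesssim\eta r^{-2},\qquad e\lesssim\eta^2r^{-6}, \tag{14}$$

and $\xi=r^{-3}\vec x\,\varphi+O_1(r^{-5/2})$ for a constant spinor $\varphi$.

The flux of $Y_i$ at infinity is $-8\pi\langle\varphi,\psi_0\iota_i\rangle$. It vanishes because $\operatorname{div}Y_i=0$. So $\varphi$ is a real multiple of $\psi_0$. Since $\langle\vec x\,\psi_0,\psi_0\rangle=0$, the function $\Phi$ has no dipole term:

$$\Phi=1+O_1(r^{-5/2}). \tag{15}$$

**Step 5. Harmonic coordinates.** Let $M'=M\setminus\{r\ge3\}$. Let $\chi$ be a cut-off supported in the interior of $N$ and equal to $1$ for $r\ge3$. Exhaust $M$ by smooth connected domains consisting of $N$ and a compact set.

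On each domain, solve for a harmonic function $\chi x^i+v$ with Neumann boundary condition, where $v$ decays and has finite Dirichlet energy. The Lax–Milgram theorem gives $\|\nabla v\|_{L^2}\lesssim1$. Interior estimates bound $v$ and $\partial v$ for $r\ge3$, and the maximum principle then bounds the solution on $M'$.

In the limit, we obtain harmonic functions $X^i$ with zero flux through large spheres, such that $\partial(X^i-x^i)\in L^2(N)$ and

$$|X^i|\lesssim1\ \text{ on }M',\qquad |X^i-x^i|+r|\partial(X^i-x^i)|\lesssim r^{-1/2}\ \text{ for }r\ge3 .$$

Let $\sigma_i=\nabla X^i\,\psi-\psi\iota_i$, so that $|\sigma_i|=|\psi|\,|\nabla X^i-T_i|$. We claim that

$$\|\sigma_i\|_{L^2(M)}\lesssim\eta. \tag{16}$$

To prove this, let $u$ be a compactly supported function. Testing $\Delta X^i=0$ against $X^iu^2$ gives

$$\int u^2|\nabla X^i|^2\le4\sup_{\operatorname{supp}u}|X^i|^2\int|\nabla u|^2 .$$

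Take for $u$ the norm of a spinor $\kappa$, cut off between $r=5$ and $r=6$. We get

$$\int_{M\setminus\{r\ge5\}}|\kappa|^2|\nabla X^i|^2\lesssim\|\kappa\|_*^2. \tag{17}$$

This constant does not depend on the geometry of $M'$. Together with (14), it shows in particular that $\sigma_i\in L^2(M)$.

Since $X^i$ and $\psi$ are harmonic, $D\sigma_i=-2\nabla_{\nabla X^i}\psi$. For compactly supported $\kappa$, we use (12) and (17) inside $r=5$, and (14) and Hardy's inequality outside. With (7), this gives

$$\Big|\int\langle D\kappa,\sigma_i\rangle\Big|\le2\int|\kappa|\,|\nabla X^i|\,|\nabla\psi|\lesssim\eta\|\kappa\|_*\lesssim\eta\|D\kappa\|_{L^2}.$$

The spinors $D\kappa$ are dense in $L^2$ by Step 1. This proves (16).

For $r\ge3$, we have $|\partial(X^i-x^i)|\lesssim|\sigma_i|+|\xi|+|\bar g-\delta|$; where $|\xi|\ge\frac12$, this holds because the left side is bounded. The right side is $O(\eta)$ in $L^2$. Therefore

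$$\|X^i-x^i\|_{L^6(A)}+\|Y_i-\partial_i\|_{L^2(A)}+\|\Phi-1\|_{L^2(A)}\lesssim\eta. \tag{18}$$

Also, (12), (14) and (16) give

$$\int|X^i|\,e+\int|\sigma_i|\sqrt e\ \lesssim\ \eta^2. \tag{19}$$

**Step 6. The height of the graph.** The function $f$ may be unbounded. We claim that, for some $L\lesssim1$ with $L>\sup_N|f|$,

$$\int_{\{|f|>L\}}\Phi\lesssim\eta^2. \tag{20}$$

Choose $L_1\lesssim1$ so large that $F=(\pm f-2X^1-L_1)_+$ vanishes near $r=3$. We regard $F$ as a function on $M'$, extended by zero. Since $|df|<1$, on $\{F>0\}$ we have

$$Y_1\cdot\nabla F\le-\Phi+2|\psi||\sigma_1| .$$

Test $\operatorname{div}Y_1=0$ against $\min(F,\ell)$ and let $\ell\to\infty$. This gives

$$\int_{\{F>0\}}\Phi\le2\int_{\{F>0\}}|\psi||\sigma_1|,\qquad\text{hence}\qquad \int_{\{F>0\}}\Phi\le4\|\sigma_1\|_{L^2}^2 .$$

As $X^1$ is bounded on $M'$, (20) follows from (16). Let $\tilde f$ be the truncation of $f$ at $\pm L$.

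**Step 7. The moments.** For the center of mass, consider

$$\mathcal V^i=X^iU_0-\Phi\nabla X^i+\tilde f\,U_i .$$

The last term has no singular divergence on the corners, because $\tilde f$ is Lipschitz and vanishes there. By (11),

$$\operatorname{div}\mathcal V^i=X^i\operatorname{div}U_0+\tilde f\operatorname{div}U_i-\Phi\,q\cdot(\nabla X^i-T_i)-1_{\{|f|>L\}}U_i\cdot\nabla f .$$

The third term is $O(|\sigma_i|\sqrt e)$. The fourth has integral $O(\eta^2)$ by (10), (12) and (20).

The flux of $\mathcal V^i$ at infinity vanishes. This follows from (15), the decay in Step 4, and the vanishing flux of $\nabla X^i$. Using (8), (10) and (19), we get

$$0=\int_A\big(X^i\bar\mu\,\Phi+f\,\bar\jmath(Y_i)\big)+O(\eta^2)=-8\pi C_i+O(\eta^2).$$

The last equality uses (H1), (18) and the $O(\eta)$ bounds on $f$ and $\partial f$.

Now suppose there are no corners. Integrating (10) gives $P_i=O(\eta^2)$ in the same way. For cyclic $(i,k,l)$, consider

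$$\mathcal W_l=X^iU_k-X^kU_i+(Y_l-\Phi\nabla X^l)\times\nabla f .$$

The divergence of the last term is

$$\Phi\,\nabla f\cdot\operatorname{curl}T_l+\nabla f\cdot\big(\nabla\Phi\times(T_l-\nabla X^l)\big).$$

In the divergence of the first two terms, we replace $\nabla X^i$ and $\nabla X^k$ by $T_i$ and $T_k$, at a cost $O((|\sigma_i|+|\sigma_k|)\sqrt e)$. The terms containing $\operatorname{curl}T_l$ then cancel by (11). We obtain

$$\operatorname{div}\mathcal W_l=1_A\big(X^i\bar\jmath(Y_k)-X^k\bar\jmath(Y_i)\big)+O\Big(\sum_n\big(|X^n|e+|\sigma_n|\sqrt e\big)\Big).$$

The divergence also vanishes at the zeros of $\psi$, where $\mathcal W_l$ vanishes quadratically.

At infinity, only the leading part $(\Delta_\delta f)\delta-\partial^2f$ of $\Pi$ can contribute to the flux of $\mathcal W_l$. This tensor is symmetric and divergence free for every function $f$. Extending $f$ smoothly into the ball shows that its flux against a Euclidean Killing field is zero. Hence (18) and (19) give $J_l=O(\eta^2)$. ∎

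## 7. Isolated systems with bounded center of mass and angular momentum

### 7.1. Finite regions

**Theorem 7.1.** *There are universal constants $\varepsilon_0>0$ and $\Lambda$ with the following property. Let $(\Omega,g,K)$ be a compact initial data set satisfying the DEC. Suppose that a collar of $\partial\Omega$ has coordinates $\{R\le r\le3R\}$, with $\partial\Omega=\{r=3R\}$, in which $[h,K]\le\varepsilon<\varepsilon_0$. Then the charges on $\partial\Omega$ satisfy*

$$|\vec P|+\frac{|\vec C|+|\vec J|}R\le\Lambda\,(E+\Lambda\varepsilon^2R).$$

*Proof.* By scaling and Remark 5.3, we may assume that $R=1$ and $\mu>|j|$. Extend $(h,K)$ smoothly to $r\ge3$, so that $[h,K]\lesssim\varepsilon$ and both tensors vanish for $r\ge4$. Let $f$ and $M_0$ be given by Theorem 5.2(a). Then (H3) holds, and (H1) holds with $\varepsilon$ replaced by a fixed multiple. There are no corners.

It remains to check (H2). The spheres $\mathbb S_r$ with $r>1$ are untrapped. The maximum principle, applied at an outermost point of the frontier of $M_0$, shows that $M_0\supset\{r>1\}$.

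Let $r_0=\frac32$ and

$$\beta(r)=\int_r^\infty\big((s/r_0)^3-1\big)^{-1/2}ds .$$

The graph of $\beta$ has bounded curvature, is vertical at $r_0$, and has Euclidean mean curvature $-\frac12r_0^{3/2}r^{-5/2}$. For small $\varepsilon_0$, the functions $\beta$ and $-\beta$ are therefore a strict supersolution and a strict subsolution of Jang's equation.

The function $f-\beta$ tends to zero at infinity. It has no positive maximum in $r>r_0$ by comparison, and none on $r=r_0$ because $\beta'(r_0)=-\infty$. The same applies to $-f-\beta$. Thus $|f|\le\beta\lesssim r^{-1/2}$.

The interior gradient estimate for Jang's equation [E, Lemma 2.1] depends only on the oscillation of $f$, on $g$ in $C^2$, and on $K$ in $C^1$. Together with Schauder estimates on balls of radius comparable to $r$, it gives (H2) with a universal $\Lambda_0$.

By (2) and (3), the charges of Definition 6.1 differ from those on $\partial\Omega$ by $O(\varepsilon^2)$. Proposition 6.2 gives $E\ge-\Lambda\varepsilon^2$, so $|E|\le E+2\Lambda\varepsilon^2$. The claim follows. ∎

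### 7.2. Spatial infinity

**Theorem 7.2.** *Let $(M,g,K)$ satisfy the DEC and consist of a compact set and one end. Suppose that the end satisfies the Regge–Teitelboim conditions with radius $R$ and amplitude $a$, and that $\int_{r\ge R}r\mu\,dx<\infty$. Then the ADM charges satisfy*

$$|\vec C|+|\vec J|\le\Lambda_{\tau,\tau'}\Big(ER+a^2R^2+\int_{r\ge R}r\mu\,dx\Big).$$

*In particular, if $\mu=0$ for $r\ge R$, $E>0$ and $a^2\le E/R$, then*

$$|\vec z_{\rm ADM}|\le2\Lambda_{\tau,\tau'}R,\qquad|\vec J|\le2\Lambda_{\tau,\tau'}RE .$$

*Proof.* We allow constants to depend on $\tau$ and $\tau'$. Choose a universal $\lambda$ with $\lambda^{-1/2}<\varepsilon_0$. Theorem 7.1 applies with the collar $\{\lambda R\le r\le3\lambda R\}$ and $\varepsilon\le a\lambda^{-1/2}$.

By (2), (3) and $\mu\ge0$, the energy on $\mathbb S_{3\lambda R}$ is at most

$$E+\Lambda\int_R^\infty a^2(R/r)^{2\tau}dr\le E+\Lambda a^2R .$$

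Only the odd parts of $\mu^{\rm lin}$ and $j^{\rm lin}$ contribute to the changes of $\vec C$ and $\vec J$ in (3). The substitution $(h,K)(\vec x)\mapsto(h,-K)(-\vec x)$ replaces $(\mu,j)(\vec x)$ by $(\mu,j)(-\vec x)$, and does the same to their linearizations. So the odd parts of $\mu-\mu^{\rm lin}$ and $j-j^{\rm lin}$ are $O(a^2r^{-2}(R/r)^{\tau+\tau'})$.

Since $\tau+\tau'>2$ and $|j|\le\mu$, the charges $\vec C$ and $\vec J$ converge. Their limits differ from their values on $\mathbb S_{3\lambda R}$ by $O(a^2R^2+\int_{r\ge R}r\mu\,dx)$. Combining this with Theorem 7.1 and $E\ge0$ proves the claim. ∎

**Remark 7.3.** A gravitational wave of amplitude $a$ and wavelength $R$ carries energy of order $a^2R$. So the condition $a^2\le E/R$ says that radiation outside radius $R$ is not allowed much more energy than the whole system has. Under this condition, a direct estimate of the surface integrals gives only $|\vec z_{\rm ADM}|\lesssim R\,(R/E)^{1/2}$.

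The order of our bound is attained by a small spherical star centered at distance $R/2$ from the origin. Parity is used only to pass to the limit, and the examples of [CN] show that the limit can fail to exist without it. The bound also applies to the coordinate CMC-center of mass whenever this agrees with $\vec z_{\rm ADM}$ [H, N].

## 8. The quasi-local center of mass

**Theorem 8.1.** *There is a universal constant $\Lambda$ with the following property. Let $(\Omega,g,K)$ be as in Definition 4.2 and satisfy the DEC. Suppose that the embedded surface $\Sigma$ lies in $\overline{B_R(0)}$ and has principal curvatures at least $1/R$. Then*

$$|\vec C(\Sigma)|\le\Lambda R\;m(\Sigma).$$

*Equivalently, $\int_\Sigma V(H_0-|\mathbf H|)\,dA\ge0$ for every affine function $V$ that is nonnegative on $B_{\Lambda R}(0)$.*

By Blaschke's rolling theorem, after a translation one can take $R$ to be the largest radius of curvature of $\Sigma$.

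*Proof.* We may assume that $R=1$ and $\mu>|j|$. Write $m=m(\Sigma)$. The idea is to attach an exterior which becomes $\sqrt m$-close to flat, while changing mass and mass moment only by $O(m)$.

**Step 1. The Shi–Tam extension.** Let $\Sigma_t$ be the parallel surface at distance $t$ outside $\Sigma$. Denote its metric, mean curvature and Gauss curvature by $\gamma_t$, $H_t$ and $\mathcal K_t$. Its radii of curvature lie in $(t,1+t]$.

For $u>0$, the time-symmetric data with metric $u^2dt^2+\gamma_t$ have energy density $\mu_u$ given by

$$u\mu_u=u^{-2}H_t\,\partial_tu-\Delta_tu+\mathcal K_t(u-u^{-1}). \tag{21}$$

For affine $V$, put

$$I_u(V,t)=\int_{\Sigma_t}VH_t(1-u^{-1})\,dA .$$

Using $\partial_t(H_t\,dA)=2\mathcal K_t\,dA$ and $\Delta_tV=-H_t\partial_\nu V$, we obtain

$$\frac d{dt}I_u(V,t)=\int_{\Sigma_t}Vu\mu_u\,dA-\int_{\Sigma_t}(V\mathcal K_t+H_t\partial_\nu V)\frac{(1-u)^2}u\,dA. \tag{22}$$

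This is the monotonicity formula of [ST], in the weighted form of [LM].

By [ST, §§2, 4], the equation $\mu_u=0$ has a positive solution for all later times, for any smooth positive initial value. The resulting metric is asymptotically flat, and $I_u(1,t)$ decreases to $8\pi$ times its ADM mass.

Start with $u=H_0/|\mathbf H|$ on $\Sigma$. Glue this exterior, with $f=0$, to the Jang manifold of $\Omega$ given by Theorem 5.2(b). Condition (H3) holds, and (H4) holds by (6).

The ADM mass of the glued manifold is nonnegative, as in [LY, WY]. Indeed, (7) and (8) hold without the term on $A$, and the flux of $U_0$ is now $8\pi$ times the ADM mass. Consequently $m\ge0$ and

$$\int_0^\infty\!\!\int_{\Sigma_t}\mathcal K_t\frac{(1-u)^2}u\,dA\,dt\le8\pi m. \tag{23}$$

Since $|\vec x+(H_t/\mathcal K_t)\nu|\le3(1+t)$, the quantities $I_u(1,t)$ and $I_u(x^i,t)$ change only by $O(m)$ on bounded time intervals.

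Moreover, $\int_\Sigma|\mathbf H|\le\int_\Sigma H_0\le8\pi$, so $|\vec C(\Sigma)|\le2$. We may therefore assume that $m$ is smaller than any given universal constant.

**Step 2. Truncation.** The maximum principle gives $u^2\le(1+t)/t$, but there is no uniform lower bound for $u$. By (23), we can choose $t_1\in[1,2]$ with $\int_{\Sigma_{t_1}}(1-u)^2u^{-1}dA\lesssim m$.

Choose a smooth function $v\ge u$ on $\Sigma_{t_1}$ with $v=u$ where $u\ge\frac34$, and $\frac12\le v\le\frac34$ elsewhere. Then

$$0\le u^{-1}-v^{-1}\le16\,(1-u)^2u^{-1}.$$

So $I_v(V,t_1)=I_u(V,t_1)+O(m)$ for $V=1$ and $V=x^i$.

Solve $\mu_v=0$ for $t\ge t_1$, and replace the exterior of $\Sigma_{t_1}$ by this solution. The new corner satisfies (H4), because $H_t/u\ge H_t/v$. The argument of Step 1 applies again and gives

$$\int_{t_1}^\infty\!\!\int_{\Sigma_t}\mathcal K_t\frac{(1-v)^2}v\,dA\,dt\lesssim m. \tag{24}$$

By the maximum principle, $\frac12\le v\le\sqrt2$.

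**Step 3. Smoothing.** The function $y=v-1$ solves

$$H_t\,\partial_ty=v^2\Delta_ty-\mathcal K_t\,v(v+1)\,y .$$

Let $\lambda$ be large, and consider $\lambda\le t\le5\lambda$. After scaling by $\lambda^{-1}$, the surfaces $\Sigma_t$ are radial graphs with bounded curvature. Their metrics, normals and mean curvatures are within $O(1/\lambda)$ of those of round spheres.

In the coordinates given by $t$ and the direction of $\vec x$, the equation is thus uniformly parabolic with bounded coefficients. Its leading coefficients are within $O(1/\lambda+\sup|y|)$ of those of $\partial_t-\frac1{2t}\Delta_{\mathbb S^2}$. We fix $\lambda$ to be a universal constant, large enough for the $L^6$ estimate below.

The local maximum principle [Li, Ch. VII] and (24) give $|y|\lesssim\sqrt m$ for $\frac54\lambda\le t\le5\lambda$. As $m$ is small, the leading coefficients are then uniformly close to those of the heat operator. The interior $L^6$ estimate [Li, Ch. VII] therefore applies and gives

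$$\|y\|_{L^\infty}+\|\partial_ty\|_{L^6}+\|\nabla_{\Sigma_t}y\|_{L^6}+\|\nabla^2_{\Sigma_t}y\|_{L^6}\lesssim\sqrt m\qquad\text{on }\ \tfrac32\lambda\le t\le5\lambda .$$

**Step 4. Cutting off.** Let $T=3\lambda+2$. Replace $v$ by $\tilde v=1+\theta(t)y$, where $\theta$ is a cut-off with $\theta=1$ for $t\le T$ and $\theta=0$ for $t\ge T+1$. In Cartesian coordinates, the new metric is $\delta+(\tilde v^2-1)dt^2$.

We have $|r-t|\le1$, and the Hessian of $t$ is bounded. By Step 3 and (21), the glued manifold, scaled by $\lambda^{-1}$, is $\varepsilon$-admissible with $\varepsilon\lesssim\sqrt m$. Condition (H2) is trivial, since $f=0$ on the end.

Integrating (22) for $\tilde v$ from $T$ to $T+1$ gives

$$-\int V\mu_{\tilde v}\,dx=I_v(V,T)+O(m)\qquad\text{for }V=1,\ V=x^i .$$

By Steps 1 and 2 and (24), $I_v(1,T)=O(m)$ and $I_v(x^i,T)=8\pi C_i(\Sigma)+O(m)$. Proposition 6.2 now gives $|\vec C(\Sigma)|\lesssim m$. ∎

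| | NG and SR | GR |
|---|---|---|
| positive density | $\rho$ | $e$ on the Jang graph |
| potential | $U$ | $\Phi=\lvert\psi\rvert^2$ |
| position | $\vec x$ | harmonic coordinates $X^i$ |
| center of mass | $\lvert\vec C\rvert\le RE$ | Theorems 7.1, 7.2, 8.1 |
| angular momentum (SR) | $\lvert\vec J\rvert\le RE$ | Theorems 7.1, 7.2 |

*Figure 1. Bounds on the center of mass and the angular momentum, and the objects used to prove them. The best constants in GR, and an analog of Theorem 8.1 for the angular momentum, remain open.*
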